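\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\ratmap}{\dashrightarrow}

\title[Unirulings and decompositions of the diagonal]{Degrees of unirulings of varieties \\ with a decomposition of the diagonal}
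\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every integer $m \ge 2$ we construct a smooth projective unirational complex variety which has an integral Chow decomposition of the diagonal, and all of whose unirulings have degree divisible by $m$.
No generically finite cover of it of degree not divisible by $m$ is stably birational to a variety of smaller dimension.
Rationally connected examples exist with $m$ exponentially large in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares two obstructions to rationality, one coming from covering families of rational curves and the other from $0$-cycles.
Let $X$ be a smooth projective rationally connected complex variety of dimension $n$.
A {\it uniruling} of $X$ is a dominant rational map $T \times \mbP^1 \ratmap X$ with $\dim T = n-1$.
We write $u(X)$ for the greatest common divisor of the degrees of all unirulings, so that $u(X) = 1$ when $X$ is ruled.

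We begin with what is known about this number.
By reduction to inseparable covers in characteristic $p$, Koll\'ar \cite{Kol1} showed that a prime $p$ divides $u(X)$ when $X \subset \mbP^{n+1}$ is a very general hypersurface of degree at least $p \lceil (n+3)/(p+1) \rceil$ and $n \ge 3$.
His bound for non-ruledness was recently improved by Fiammengo \cite{Fia}.
The differential forms found by Koll\'ar also obstruct an integral decomposition of the diagonal, that is, universal $\CH_0$-triviality.
This was observed by Totaro \cite{Tot2} and made quantitative by Chatzistamatiou and Levine \cite{CL}; see \cite{Sch} for stronger bounds by a different method.

Several varieties with a decomposition of the diagonal are known to be irrational.
Special smooth cubic threefolds are examples, by \cite{CG}, \cite{Voi} and \cite{CT}.
Yang, Yu and Zhu \cite{YYZ} found such threefolds with unirational parametrizations of degrees $2$ and $3$, and hence with $u(X) = 1$.
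The preprints \cite{A1} and \cite{A2} give retract rational varieties that are not stably rational, and stably $\mbA^1$-connected varieties that are not $\mbA^1$-connected.

The two obstructions are formally related.
Using the rational curves of a uniruling, one moves $u(X)$ times the generic point of $X$ into a divisor modulo rational equivalence.
A decomposition of the diagonal moves the generic point itself to a constant point.
It is therefore natural to ask whether a decomposition of the diagonal forces $u(X) = 1$, or at least bounds $u(X)$.
We show that it does neither.

\begin{Thm} \label{mainthm}
Let $m \ge 2$ be an integer and let $d$ be the largest prime power dividing $m$.
For every $n \ge 2d+8$ there is a smooth projective rationally connected complex variety $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item $X$ is universally $\CH_0$-trivial.
\item The degree of every uniruling of $X$ is divisible by $m$.
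\end{enumerate}
For infinitely many $n$, the variety $X$ can be chosen to be unirational.
\end{Thm}

The examples are given by the explicit equations \eqref{eq:fib} and \eqref{eq:cov}, and they are birational to double covers of $\mbP^n$.
They carry two fibrations over rational varieties, one in Enriques surfaces and one in Godeaux surfaces, and property (1) comes from playing these against each other.
Because of (1), no invariant that is killed by a decomposition of the diagonal can detect (2).
The main step, Proposition \ref{prop:rigid}, instead controls the $R$-equivalence class of the generic point by means of an inseparable reduction at each prime dividing $m$.
It gives the following stronger form of (2).

\begin{Thm} \label{mainthmgen}
The variety $X$ in Theorem \ref{mainthm} can be chosen so that the following holds.
If a dominant generically finite rational map $X' \ratmap X$ is a composite
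\[
X' \ratmap T \times \mbP^i \ratmap X
\]
for some $i \ge 1$ and some variety $T$ with $\dim T < n$, then its degree is divisible by $m$.
\end{Thm}

We record two consequences.

\begin{Cor} \label{cor1}
Let $X$ be as in Theorem \ref{mainthmgen} and let $X' \ratmap X$ be dominant and generically finite of degree not divisible by $m$.
Then $X'$ is not stably birational to any variety of dimension less than $n$.
\end{Cor}

\begin{Cor} \label{cor2}
For every $n \ge 12$ there is a smooth projective rationally connected complex $n$-fold $X$ which is universally $\CH_0$-trivial and for which $u(X)$ is divisible by $\lcm (1,2,\dots,\lfloor n/2 \rfloor - 4)$.
In particular, $u(X)$ can grow exponentially with $n$.
\end{Cor}

We do not determine the exact value of $u(X)$ for our examples.
The construction gives no example of dimension less than $12$, and it does not settle the same question for Fano manifolds.

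\section{Preliminaries} \label{sec:prelim}

Here we fix terminology, quote the results that will be used, and outline the argument.
Throughout the paper $k = \overline{\mbQ}$, and $K = \bigcup_{e \ge 1} k((t^{1/e}))$ is the field of Puiseux series.
The field $K$ is algebraically closed and has the cardinality of the continuum, so it is isomorphic to $\mbC$.
It is therefore enough to construct the examples over $K$.

\begin{Def}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic zero, with function field $F$.
Let $\delta_X \in X(F)$ be the point given by the diagonal.
\begin{enumerate}
\item A class in $\CH_0 (X_F)$ is {\it constant} if it comes from $\CH_0 (X)$.
\item The {\it torsion order} $\Tor (X)$ is the order of $\delta_X$ modulo the constant classes.
\item $X$ is {\it universally $\CH_0$-trivial} if $\deg \colon \CH_0 (X_E) \to \mbZ$ is bijective for every extension $E$ of the ground field.
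\end{enumerate}
\end{Def}

We write $A_0$ for the kernel of the degree map.
The group $A_0$ is a birational invariant of smooth projective varieties over any field.

\begin{Lem}[\cite{BS}, \cite{ACTP}, \cite{CL}] \label{lem:tor}
The torsion order is a birational invariant.
If it is finite, then it annihilates $A_0 (X_E)$ for every extension $E$ of the ground field.
In particular, $X$ is universally $\CH_0$-trivial if and only if $\Tor (X) = 1$.
\end{Lem}

Two points of $X(E)$ are {\it directly $R$-equivalent} if they are the images of $0$ and $\infty$ under a morphism $\mbP^1_E \to X_E$.
This relation generates {\it $R$-equivalence}.
We call an $E$-point {\it generic} if the image of $\Spec E \to X$ is the generic point of $X$.

\begin{Lem} \label{lem:val}
Let $E$ be a valued field of characteristic zero with value group $\mbQ$, and let $E'/E$ be a finite extension whose degree is not divisible by an integer $q$.
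Then the valuation has an extension to $E'$ whose residue degree is not divisible by $q$.
Its value group is $\mbQ$.
\end{Lem}

\begin{proof}
The degree $[E':E]$ is the sum, over all extensions of the valuation, of the degrees of the corresponding extensions of henselizations.
One of these degrees is not divisible by $q$, and it is a multiple of the residue degree by Ostrowski's theorem (see \cite{EP}).
The value group does not change because it is divisible.
\end{proof}

The next classical result is needed only for the last sentence of Theorem \ref{mainthm}.

\begin{Thm}[\cite{Pre}, \cite{PS}] \label{thm:pred}
For every $d \ge 2$ there are integers $e$ and $r_0$ with the following property.
Let $r \ge r_0$, and let $B$ be the projective space of hypersurfaces of degree $d$ in $\mbP^r_K$ containing a fixed linear subspace of dimension $e$.
Then the generic member of this family is unirational over $K(B)$.
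\end{Thm}

The variety $X$ of Theorem \ref{mainthm} is built as a fibration in Fano hypersurfaces over an affine space, so it is rationally connected.
Section \ref{sec:twist} provides the tools to show that $\Tor (X)$ is both a power of $2$ and a power of $5$.
In Section \ref{sec:red} we specialize twice.
At $t = 0$ the variety acquires a fibration over a base which is not uniruled, so a rational curve through the generic point stays in a fiber.
Modulo a prime $p \mid m$, the equation of that fiber involves only $q$th powers, where $q$ is the exact power of $p$ dividing $m$.
The reduced fiber then has a single point over any extension of degree not divisible by $q$.

\section{Twists of two cyclic covers of the plane} \label{sec:twist}

We construct two surfaces with coprime torsion orders which are not uniruled, and then study the varieties obtained by twisting them.

\subsection{Pluricanonical forms on quotients}

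The following is a simple form of the Reid--Tai argument.

\begin{Lem} \label{lem:quot}
Let a finite group $\Gamma$ of prime exponent $\ell$ act faithfully on a smooth projective $k$-variety $V$, and let $\omega$ be a nonzero regular $j$-canonical form on $V$, where $j \ge 1$.
Assume that the fixed locus of each nontrivial element of $\Gamma$ has codimension at least $2$.
If $\ell > 2$, assume moreover that these loci lie in the support of a $\Gamma$-invariant effective divisor $D$ with $\operatorname{div} (\omega) \ge j (\ell - 2) D$.
Then a smooth projective model of $V/\Gamma$ has a nonzero regular pluricanonical form.
\end{Lem}

\begin{proof}
After replacing $\omega$ by the product of its conjugates, we may assume that it is invariant.
It then descends to a rational $j$-canonical form on the model.
Let $v$ be the valuation of a prime divisor of the model, and let $v'$ be a divisorial valuation of $k(V)$ above $v$.
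The inertia group of $v'$ is cyclic, so the ramification index $\varepsilon$ is $1$ or $\ell$.
We have
\[
\ord_{v'} (\omega) + j = \varepsilon \, (\ord_v (\omega) + j).
\]
If $\varepsilon = 1$, then $\ord_v (\omega) \ge 0$.
If $\varepsilon = \ell$, then the center of $v'$ on $V$ is fixed pointwise by the inertia group.
It has codimension at least $2$, so the discrepancy of $v'$ is at least $1$, and it lies in $D$ when $\ell > 2$.
Thus $\ord_{v'} (\omega) \ge j + j (\ell - 2)$, and again $\ord_v (\omega) \ge 0$.
\end{proof}

\subsection{The two surfaces}

The letter $s$ will stand for a pair of variables.

\begin{Prop} \label{prop:surf}
For $\ell \in \{2,5\}$ there is a nonzero polynomial $f \in k[s]$, not an $\ell$th power, such that a smooth projective model $Y$ of the surface $z^{\ell} = f(s)$ has a nonzero regular pluricanonical form and $\Tor (Y)$ divides $\ell$.
\end{Prop}

\begin{proof}
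We first construct $k(Y)$ as a Galois extension of $k(\mbP^2)$ with group $G \cong (\mbZ/\ell)^2$.
Each of its intermediate fields of degree $\ell$ will be generated by an $\ell$th root of a function of the form
\begin{equation} \label{eq:coord}
\xi \eta^{e}, \qquad \text{where } e \in \mbZ \text{ and } k(\xi,\eta) = k(\mbP^2).
\end{equation}
Such a field is rational, since it is generated over $k$ by that root and $\eta$.
We will use the fact that two pencils of lines with distinct centers define a birational map $\mbP^2 \ratmap \mbP^1 \times \mbP^1$.

Let $\ell = 2$.
Choose linear forms $l_1,\dots,l_6$ defining six lines, no three of which are concurrent.
The equations $z_i^2 = l_i$ define a K3 surface $V \subset \mbP^5$, which is a smooth intersection of three diagonal quadrics.
Let $k(Y)$ be generated over $k(\mbP^2)$ by $z_1 z_2/z_5 z_6$ and $z_3 z_4/z_5 z_6$.
Its three quadratic subfields are given by the square roots of
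\[
(l_1/l_5)(l_2/l_6), \qquad (l_3/l_5)(l_4/l_6), \qquad (l_1/l_3)(l_2/l_4),
\]
which have the form \eqref{eq:coord}.
The Galois group of $k(V)/k(Y)$ consists of the sign changes $(\epsilon_i)$ with $\epsilon_1 \epsilon_2 = \epsilon_3 \epsilon_4 = \epsilon_5 \epsilon_6$, taken up to a global sign.
A nontrivial element changes two, three or four signs, so its fixed points lie over the intersection points of the lines.
Lemma \ref{lem:quot} gives a pluricanonical form on $Y$.

Let $\ell = 5$.
Let $V$ be the quintic surface $z_1^5 + \dots + z_4^5 = 0$, and let $Y$ be its quotient by the action $z_i \mapsto \zeta^i z_i$ of the fifth roots of unity.
The action is free, so $Y$ has ample canonical class.
Put $l_i = z_i^5$ and identify $\mbP^2$ with the plane $\sum l_i = 0$.
Then $k(Y)$ is the Kummer extension of $k(\mbP^2)$ associated with the monomials in the $l_i$ whose exponents lie in
\[
C = \Bigl\{ (e_1,\dots,e_4) \in \mbF_5^4 \Bigm| \sum e_i = \sum i e_i = 0 \Bigr\} \cong \mbF_5^2.
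\]
Four of the six lines in $C$ are spanned by a vector with exactly one zero entry, and these give functions $(l_a/l_c)(l_b/l_c)^e$ with $a,b,c$ distinct.
The other two are spanned by $(1,-1,-1,1)$ and $(1,2,-2,-1)$, and give $(l_1/l_2)(l_4/l_3)$ and $(l_1/l_4)(l_2/l_3)^2$.
All six functions have the form \eqref{eq:coord}.

In both cases $k(Y)$ is cyclic of degree $\ell$ over a rational subfield $k(s)$, and Kummer theory provides $f$.

We bound the torsion order by the group ring argument of Inose and Mizukami \cite{IM}.
For every nontrivial subgroup $H \subset G$ the field $k(Y)^H$ is rational.
Choose the model $Y$ so that each of these subfields comes from a morphism $\pi_H \colon Y \to \mbP^2$.
The $0$-cycle
\[
N_H = \sum_{\gamma \in H} \gamma \delta_Y = \pi_H^* {\pi_H}_* \delta_Y
\]
is constant, because any two rational points of $\mbP^2$ are rationally equivalent.
The $\ell + 1$ subgroups of order $\ell$ cover each nontrivial element of $G$ exactly once.
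Hence $\ell \delta_Y = \sum_{|H| = \ell} N_H - N_G$ is constant.
\end{proof}

In the remainder of this section, $\ell$, $f$ and $Y$ are as in Proposition \ref{prop:surf}.

\subsection{Twisted families}

For a field $E \supset k$ and $w \in E^{\times}$, the surface $\lambda^{\ell} f(s) = w$ over $E$ becomes birational to $Y$ over $E (w^{1/\ell})$, through $z = w^{1/\ell}/\lambda$.
In particular it is geometrically integral.
The next statement is an instance of a general bound for torsion orders of fibrations; compare \cite[Section 4]{A2}.

\begin{Lem} \label{lem:twisttor}
Let $E = K(\mbP^M)$ and $w \in E^{\times}$.
Let $X$ be a smooth projective $K$-variety whose function field $F$ is that of the surface $\lambda^{\ell} f(s) = w$ over $E$.
Then $\Tor (X)$ divides $\ell^3$.
\end{Lem}

\begin{proof}
We may assume that the inclusion $E \subset F$ comes from a morphism $\pi \colon X \to \mbP^M$.
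Let $Q$ be its generic fiber.
Put $E' = E(w^{1/\ell})$ and $e = [E':E] \in \{1,\ell\}$.
By Proposition \ref{prop:surf} and Lemma \ref{lem:tor}, the group $A_0$ of $Q$ over any extension of $E'$ is killed by $\ell$.
Taking norms, we get $\ell^2 A_0 (Q_F) = 0$.

The $k$-points of $Y$ are dense, so $Q$ has an $E'$-point.
It gives a morphism $\sigma \colon B \to X$ from a smooth projective model $B$ of $E'$ such that $\rho = \pi \circ \sigma$ is generically finite of degree $e$.
The cycle
\[
e \delta_X - \sigma_* \rho^* \pi_* \delta_X
\]
has degree zero and is supported on the fiber $Q_F \subset X_F$ over the point $\pi (\delta_X)$.
It is therefore killed by $\ell^2$.
The class $\pi_* \delta_X$ is constant, and hence so is $\sigma_* \rho^* \pi_* \delta_X$.
It follows that $\ell^2 e \delta_X$ is constant.
\end{proof}

\begin{Lem} \label{lem:twistkod}
Let $M \ge 1$ and $h(c) = 1 + c_1^{\ell (M+1)} + \dots + c_M^{\ell (M+1)}$.
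A smooth projective model of the $k$-variety
\[
\bigl( \lambda^{\ell} f(s) = h(c) \bigr) \subset \mbA^1 \times \mbA^2 \times \mbA^M
\]
has a nonzero regular pluricanonical form.
\end{Lem}

\begin{proof}
Let $H \to \mbP^M$ be the smooth cyclic cover with affine equation ${z'}^{\ell} = h(c)$, and let $D \subset H$ be the reduced ramification divisor.
The canonical form
\[
\omega_H = \frac{d c_1 \wedge \dots \wedge d c_M}{z'}
\]
has divisor $(\ell - 2) D$.
Indeed, the numerator vanishes to order $\ell - 1$ along $D$, and both the numerator and $z'$ have poles of order $M+1$ at infinity.

Choose the model $Y$ so that the covering group $\mu_{\ell}$ of $z^{\ell} = f(s)$ acts regularly on it.
Our variety is birational, through $\lambda = z'/z$, to the quotient of $Y \times H$ by the diagonal action of $\mu_{\ell}$.
The fixed locus of this action is $Y^{\mu_{\ell}} \times D$, which has codimension at least $2$.
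Take a nonzero regular $j$-canonical form $\theta$ on $Y$, and apply Lemma \ref{lem:quot} to the form $\theta \boxtimes \omega_H^{\otimes j}$ and the divisor $Y \times D$.
\end{proof}

\section{$R$-equivalence and inseparable reduction} \label{sec:red}

We now define the examples and prove the main proposition about them.

\subsection{The examples} \label{sec:ex}

Let $m$ and $d$ be as in Theorem \ref{mainthm}.
For a prime $p \mid m$, let $q_p$ be the largest power of $p$ dividing $m$.
Let $m_0$ be the product of the primes dividing $m$, and put
\[
g(y) = \sum_{p \mid m} \frac{m_0}{p} \, y^{q_p} \in \mbZ [y].
\]
This polynomial has degree $d$, and modulo $p$ it is a nonzero multiple of $y^{q_p}$.

Fix integers $N \ge r \ge d$.
Put $g_j = g(y_j)$ for $1 \le j \le r$, and let $g_{r+1},\dots,g_N \in \mbZ [y_1,\dots,y_r]$ be any polynomials of degree at most $d$.
Set $\ell_1 = 2$ and $\ell_2 = 5$, and let $f_i (s_i)$ be the polynomial given by Proposition \ref{prop:surf} for $\ell_i$, where $s_1$ and $s_2$ are two pairs of variables.
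Let $F_0$ be the rational function field over $K$ in the $n = N + r + 8$ variables
\begin{equation} \label{eq:free}
s_1, \ s_2, \quad a_1,\dots,a_N, \quad b_1, \ b_2, \quad x_1, \ x_2, \quad y_1,\dots,y_r.
\end{equation}
Define $a_0 \in F_0$ by the equation
\begin{equation} \label{eq:fib}
a_0 + \sum_{j=1}^N a_j g_j (y) + b_1 g(x_1) + b_2 g(x_2) = 0,
\end{equation}
and put
\[
h_1 = 1 + \sum_{j=0}^N a_j^{2(N+3)} + b_1^{2(N+3)}, \qquad h_2 = 1 + b_2^{10}.
\]
Finally let $F = F_0 (\lambda_1,\lambda_2)$, where
\begin{equation} \label{eq:cov}
\lambda_1^2 f_1 (s_1) = h_1 + t x_1, \qquad \lambda_2^5 f_2 (s_2) = h_2 + t x_2.
\end{equation}
The right-hand sides are nonzero and do not involve $s_1$ or $s_2$.
Since $f_i$ is not an $\ell_i$th power, $F/F_0$ has degree $10$.
We let $X$ be a smooth projective model of $F$ over $K$.

The rest of this section is devoted to the following statement.

\begin{Prop} \label{prop:rigid}
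Let $F'/F$ be a finite extension whose degree is not divisible by $m$.
Then every point of $X(F')$ which is $R$-equivalent to $\delta_X$ is generic.
\end{Prop}

\subsection{Specialization of rational curves}

We need an affine version of the specialization of $R$-equivalence (cf.\ \cite{Kol3}).

\begin{Def}
Let $V \subset \mbG^M$ be a closed subscheme over a field $E$.
A subset $\Omega \subset V(E)$ is {\it saturated} if the following holds for every $\varphi \in V (E(\tau))$.
If the coordinates of $\varphi$ are regular and nonzero at $\tau = 0$ and $\varphi (0) \in \Omega$, then they are regular and nonzero at $\tau = \infty$ and $\varphi (\infty) \in \Omega$.
\end{Def}

\begin{Lem} \label{lem:sat}
Let $(E,v)$ be a valued field with value group $\mbQ$, valuation ring $\mcO$ and residue field $\kappa$.
Let $V \subset \mbG^M$ be a closed subscheme over $\mcO$.
If $\Omega \subset V(\kappa)$ is saturated, then its inverse image in $V(\mcO)$ is a saturated subset of $V(E)$.
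\end{Lem}

\begin{proof}
Let $\varphi = (\varphi_j) \in V(E(\tau))$ be such that $\varphi (0)$ lies in $V(\mcO)$ and reduces to a point of $\Omega$.
Write $\varphi_j = A_j/B_j$ with $A_j, B_j \in E[\tau]$.
For $\rho \in \mbQ$, consider the Gauss valuation
\[
v_{\rho} \Bigl( \sum c_i \tau^i \Bigr) = \min_i \, (v(c_i) + i \rho)
\]
of $E(\tau)$.
Its residue field is $\kappa (\sigma)$, where $\sigma$ is the residue of $\tau/c$ for a chosen $c \in E$ with $v(c) = \rho$.

Call $\rho$ critical if this minimum is attained at least twice for one of the polynomials $A_j$, $B_j$.
The finitely many critical values divide $\mbQ$ into open intervals.
On each interval, each $A_j$ and each $B_j$ has a fixed dominant term.
We call the ratio $c_j \tau^{e_j}$ of these terms the dominant term of $\varphi_j$.
We say that the interval is good if all $e_j$ are zero, all $c_j$ are units, and $(\bar{c}_j) \in \Omega$.
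The interval containing all large $\rho$ is good, since the dominant term of $\varphi_j$ there is $\varphi_j (0)$.

Suppose that the interval just above a critical value $\rho$ is good.
By continuity $v_{\rho} (\varphi_j) = 0$ for all $j$, so the residues define a point $\bar{\varphi} \in V (\kappa (\sigma))$.
The leading term of $\bar{\varphi}_j$ at $\sigma = 0$ is the residue of the dominant term of $\varphi_j$ just above $\rho$.
Its leading term at $\sigma = \infty$ is the residue of the dominant term just below $\rho$.
Thus $\bar{\varphi} (0) \in \Omega$.
Since $\Omega$ is saturated, the interval just below $\rho$ is good.

By induction all the intervals are good.
On the lowest one, the dominant term of $\varphi_j$ is its leading term at $\tau = \infty$.
Hence $\varphi (\infty)$ is defined, lies in $V(\mcO)$, and reduces to a point of $\Omega$.
\end{proof}

\subsection{Diagonal equations in characteristic $p$}

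The use of inseparable equations to restrict the degrees of unirulings is due to Koll\'ar \cite{Kol1}.
We need it in the following form.
For $q = p$, this is the uniqueness of points which underlies the work of Totaro \cite{Tot1} and Scully \cite{Scu} on quasilinear hypersurfaces.

\begin{Lem} \label{lem:insep}
Let $\kappa$ be a rational function field over $\overline{\mbF}_p$, and let $c_1,\dots,c_M$ be some of its variables.
Let $q > 1$ be a power of $p$, and let $\kappa'/\kappa$ be a finite extension whose degree is not divisible by $q$.
Then the equation
\[
c_1 z_1^q + \dots + c_M z_M^q = 0
\]
has only the zero solution in the rational function field $\kappa' (\tau)$.
\end{Lem}

\begin{proof}
Let $\kappa_s$ be the separable closure of $\kappa$ in $\kappa'$.
The degree $[\kappa' : \kappa_s]$ divides $q/p$.
So for $z_i \in \kappa' (\tau)$, the element $z_i^{q/p}$ lies in $\kappa_s (\tau)$, and $z_i^q$ is a $p$th power in $\kappa_s (\tau)$.
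Differentiating the equation in this field gives $\sum z_i^q \, d c_i = 0$.
The forms $d c_i$ are linearly independent because $\kappa_s (\tau)/\kappa$ is separable.
Hence $z_i = 0$ for all $i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

Choose a prime $p \mid m$ such that $q = q_p$ does not divide $[F':F]$.
Let $V$ be the closed subscheme defined by \eqref{eq:fib} and \eqref{eq:cov} in the torus over $k[t]$ whose coordinates are the variables \eqref{eq:free} together with $a_0$, $\lambda_1$ and $\lambda_2$.
Let $V_0$ be its fiber over $t = 0$.

\smallskip
{\it Step 1: the $t$-adic valuation.}
Extend the $t$-adic valuation of $K$ to $F_0$ by the Gauss valuation in the variables \eqref{eq:free}.
Its residue field $E_0$ is the rational function field over $k$ in the same variables, for which we keep the same letters.
The element $h_i/f_i$ is not an $\ell_i$th power in $E_0$.
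Hence the valuation extends uniquely to $F$, with residue field
\[
E = E_0 (\lambda_1,\lambda_2), \qquad \lambda_i^{\ell_i} f_i (s_i) = h_i,
\]
of degree $10$ over $E_0$.
All the coordinates of $V$ are units for this valuation.
By Lemma \ref{lem:val}, it extends to $F'$ with a residue field $E'$ such that $q \nmid [E':E]$.

\smallskip
{\it Step 2: a $p$-adic valuation of $E$.}
Fix an extension $v$ of the $p$-adic valuation to $k$, and points $s_i^0 \in k^2$ with $f_i (s_i^0) \ne 0$.
Let $\pi$ be a large power of $p$.
Extend $v$ to $E_0$ by the Gauss valuation in the variables
\begin{equation} \label{eq:scaled}
\frac{s_i - s_i^0}{\pi}, \qquad \frac{a_j}{\pi} \ (1 \le j \le r), \qquad \frac{a_j}{\pi^2} \ (r < j \le N), \qquad \frac{b_i}{\pi}, \qquad x_i, \qquad y_j.
\end{equation}
Its residue field $\kappa$ is the rational function field over $\overline{\mbF}_p$ in their residues.

By \eqref{eq:fib}, the element $a_0/\pi$ is integral.
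So if $\pi$ is a sufficiently large power of $p$, then
\[
v \bigl( h_i f_i (s_i^0)/f_i (s_i) - 1 \bigr) > 2 v (\ell_i)
\]
for $i = 1,2$.
By Hensel's lemma, $h_i/f_i$ is an $\ell_i$th power in the henselization of $E_0$.
We can therefore embed $E$ in this henselization, which extends $v$ to $E$ with the same residue field $\kappa$ and the same value group.
By Lemma \ref{lem:val}, $v$ extends further to $E'$ with a residue field $\kappa'$ such that $q \nmid [\kappa' : \kappa]$.

\smallskip
{\it Step 3: the fiber.}
Regard $a_0,\dots,a_N,b_1,b_2 \in E$ as constants.
After division by $\pi$, equation \eqref{eq:fib} defines a closed subscheme $U \subset \mbG^{r+2}$ over the valuation ring of $E'$.
We denote its coordinates by $X_1,X_2,Y_1,\dots,Y_r$.
The elements $x_i, y_j \in E$ give an integral point of $U$, with reduction $(\bar{x},\bar{y})$.

Let $\alpha_j$ and $\beta_i$ be the residues of $a_j/\pi$ and $b_i/\pi$.
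We have $\alpha_j = 0$ for $j > r$, and $g$ reduces to a nonzero multiple of the $q$th power.
Since the special fiber of $U$ contains $(\bar{x},\bar{y})$, its equation is
\[
\sum_{j=1}^r \alpha_j (Y_j - \bar{y}_j)^q + \beta_1 (X_1 - \bar{x}_1)^q + \beta_2 (X_2 - \bar{x}_2)^q = 0.
\]
By Lemma \ref{lem:insep}, its only point over $\kappa' (\tau)$ is $(\bar{x},\bar{y})$.
This single point is thus a saturated subset of $U(\kappa')$.
By Lemma \ref{lem:sat}, the set $\Omega_1 \subset U(E')$ of integral points reducing to $(\bar{x},\bar{y})$ is saturated.

\smallskip
{\it Step 4: the base.}
Let $Z$ be the $k$-variety with coordinates $(s,\lambda,a,b)$ defined by
\[
\lambda_1^2 f_1 (s_1) = h_1 (a_0,\dots,a_N,b_1), \qquad \lambda_2^5 f_2 (s_2) = h_2 (b_2).
\]
The two equations have no variable in common, so $Z$ is a product of two varieties of the kind considered in Lemma \ref{lem:twistkod}.
A smooth projective model of $Z$ therefore has a nonzero pluricanonical form, and $Z$ is not uniruled.

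Forgetting $x$ and $y$ gives a morphism $V_0 \to Z$.
The elements $s,\lambda,a,b$ of $E$ define a generic point $\zeta \in Z(E')$, because $s_1,s_2,a_0,\dots,a_N,b_1,b_2$ are algebraically independent over $k$.
The fiber of $V_0 \to Z$ over $\zeta$ is $U_{E'}$, and in this way we view $\Omega_1$ as a subset of $V_0 (E')$.

Let $\varphi \in V_0 (E'(\tau))$ satisfy $\varphi (0) \in \Omega_1$.
Its image in $Z$ is a rational curve through a generic point.
This curve is constant, since otherwise it would spread out to a covering family of rational curves on $Z$.
Thus $\varphi \in U (E'(\tau))$, and Step 3 shows that $\Omega_1$ is saturated in $V_0 (E')$.

\smallskip
{\it Step 5: conclusion.}
Let $\Omega_2 \subset V(F')$ be the set of points which are integral for the valuation of Step 1 and reduce to a point of $\Omega_1$.
By Lemma \ref{lem:sat} it is saturated.
It contains the point given by the inclusion $F \subset F'$.

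At any point of $\Omega_1$, the values of the functions \eqref{eq:scaled} reduce to the variables of $\kappa$.
Hence the values of the functions \eqref{eq:free} at such a point are algebraically independent over $k$.
In the same way, their values at any point of $\Omega_2$ are algebraically independent over $K$.
Each point of $\Omega_2$ therefore corresponds to a $K$-embedding $F \to F'$, that is, to a generic point of $X(F')$.
Under this identification $\delta_X \in \Omega_2$.

Let $\gamma \colon \mbP^1_{F'} \to X_{F'}$ be a morphism with $\gamma (0) \in \Omega_2$.
As $\gamma (0)$ is generic, $\gamma$ gives an embedding of $F$ into the local ring of $\mbP^1_{F'}$ at $0$, and so a point $\varphi \in V (F'(\tau))$ with $\varphi (0) \in \Omega_2$.
By saturation $\varphi (\infty) \in \Omega_2$.
In particular the functions \eqref{eq:free} take algebraically independent values at $\tau = \infty$.
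The order of vanishing at $\infty$ is thus trivial on $F_0$, and hence on $F$.
So $\gamma (\infty)$ is the generic point of $X(F')$ corresponding to $\varphi (\infty)$.

This shows that $\Omega_2$ contains the whole $R$-equivalence class of $\delta_X$, and Proposition \ref{prop:rigid} follows.
\qed

\section{Proof of the main results} \label{sec:proof}

Throughout this section $X$ is one of the varieties of Section \ref{sec:ex}.

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{mainthmgen}]
We first show that $\Tor (X) = 1$.
Consider the subfield
\[
F_1 = K (s_2, \lambda_2, a_1,\dots,a_N, b_1, b_2, x_1, y_1,\dots,y_r) \subset F.
\]
It contains $x_2$ by the second equation of \eqref{eq:cov}, and then $a_0$ by \eqref{eq:fib}.
So $F$ is generated over $F_1$ by $s_1$ and $\lambda_1$, subject to the first equation of \eqref{eq:cov}.
The field $F_1$ has $n-2$ generators and $F$ has transcendence degree $n$.
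Hence $F_1$ is a rational function field, and $F$ is the function field of the surface $\lambda_1^2 f_1 (s_1) = h_1 + t x_1$ over it.
By Lemma \ref{lem:twisttor}, $\Tor (X)$ divides $2^3$.
We also see that $F$ is a quadratic extension of the rational function field $F_1 (s_1)$.

Next consider
\[
F_2 = K (s_1, \lambda_1, a_0,\dots,a_N, b_1, x_2, y_1,\dots,y_r) \subset F.
\]
It contains $x_1$ by the first equation of \eqref{eq:cov}, and then $b_2$ by \eqref{eq:fib}.
As before, $F_2$ is a rational function field in $n-2$ variables, and $F$ is the function field of the surface $\lambda_2^5 f_2 (s_2) = h_2 + t x_2$ over it.
So $\Tor (X)$ divides $5^3$.
Thus $\Tor (X) = 1$, and $X$ is universally $\CH_0$-trivial by Lemma \ref{lem:tor}.

We turn to the degrees.
Let $X' \ratmap X$ be as in Theorem \ref{mainthmgen}, let $F' = K(X')$, and let $\psi \colon T \times \mbP^i \ratmap X$ be the second map of the factorization.
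There is an $F'$-point $(\xi,\theta)$ in the domain of $\psi$ with $\psi (\xi,\theta) = \delta_X$.
Since $\mbP^i (K)$ is dense in $\mbP^i_{F'}$, we can choose $\theta^0 \in \mbP^i (K)$ such that $(\xi,\theta^0)$ also lies in the domain of $\psi$.
Restricting $\psi$ to a line through $\theta$ and $\theta^0$ in $\{\xi\} \times \mbP^i$, we see that $\delta_X$ is $R$-equivalent to $\psi (\xi,\theta^0)$.
The latter point lies in the closure of $\psi (T \times \{\theta^0\})$, which is a $K$-subvariety of dimension less than $n$, so it is not generic.
By Proposition \ref{prop:rigid}, $m$ divides $[F':F]$.
The case $X' = T \times \mbP^1$ gives Theorem \ref{mainthm} (2).

It remains to choose $r$, $N$ and $g_{r+1},\dots,g_N$ so that $X$ is rationally connected, or unirational.
Let $S = \mbA^{N+9}$ be the affine space with coordinates $s_1,s_2,\lambda_1,\lambda_2,a_0,\dots,a_N,b_1,b_2$.
Since $t \ne 0$ in $K$, equations \eqref{eq:cov} express $x_1$ and $x_2$ as polynomials on $S$.
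So $X$ is birational to the family of hypersurfaces
\begin{equation} \label{eq:hyp}
a_0' + \sum_{j=1}^N a_j g_j (y) = 0
\end{equation}
in $\mbA^r$ over $S$, where $a_0' = a_0 + b_1 g(x_1) + b_2 g(x_2)$.
The function $a_0'$ involves $\lambda_1$, so it is transcendental over $K(a_1,\dots,a_N)$.

Given $n \ge 2d+8$, take $r = d$, $N = n - d - 8$ and $g_j = 0$ for $j > r$.
The projective closure of the generic fiber of \eqref{eq:hyp} is a hypersurface of degree $d$ in $\mbP^d$.
It is smooth at infinity because its leading form is a nonzero multiple of $\sum_{j \le r} a_j y_j^d$.
It is smooth elsewhere because $a_0'$ is generic.
It is therefore a Fano variety, and it is rationally connected by \cite[V.2.13]{Kol2}.
By \cite{GHS}, a fibration with rationally connected base and general fiber is rationally connected.
Hence $X$ is rationally connected.

Finally, let $e$ and $r_0$ be as in Theorem \ref{thm:pred}.
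Take any $r \ge \max (r_0,d)$ so large that every hypersurface of degree $d$ in $\mbP^{r-1}$ contains a linear subspace of dimension $e$.
Choose $g_{r+1},\dots,g_N$ so that $1,g_1,\dots,g_N$ is a basis of the space of polynomials of degree at most $d$.
Let $\tilde{S}$ be the variety of pairs consisting of a point of $S$ and an $e$-plane $\Lambda$ in the hyperplane at infinity on which the degree $d$ part of \eqref{eq:hyp} vanishes.
This condition is linear in $a_1,\dots,a_N$.
So $\tilde{S}$ is a vector bundle over a Grassmannian, and it is a rational variety dominating $S$.

Over the function field of the Grassmannian, a linear change of coordinates moves $\Lambda$ to a fixed $e$-plane.
The generic fiber of \eqref{eq:hyp} over $\tilde{S}$ then becomes a base change of the generic hypersurface containing that plane.
By Theorem \ref{thm:pred} it is unirational over $K(\tilde{S})$, and it follows that $X$ is unirational.
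Letting $r$ grow gives infinitely many values of $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that $X' \times \mbP^j$ is birational to $T \times \mbP^i$ with $\dim T < n$.
Restricting this birational map to $X' \times \{c\}$ for a general point $c \in \mbP^j$, we factor $X' \ratmap X$ through $T \times \mbP^i$.
This contradicts Theorem \ref{mainthmgen}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Every prime power dividing $m = \lcm (1,\dots,\lfloor n/2 \rfloor - 4)$ is at most $\lfloor n/2 \rfloor - 4$, so Theorem \ref{mainthm} applies to $m$ and $n$.
By the prime number theorem, $\log m$ is asymptotic to $n/2$.
\end{proof}

\end{document}
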